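\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,microtype,indentfirst}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks,linktocpage]{hyperref}

\theoremstyle{definition}
\newtheorem{Theor}{Theorem}[subsection]
\newtheorem{Lemma}[Theor]{Lemma}
\newtheorem{Prop}[Theor]{Proposition}
\newtheorem{Def}[Theor]{Definition}
\newtheorem{Cor}[Theor]{Corollary}
\newtheorem{Ex}[Theor]{Example}
\newtheorem{Rem}[Theor]{Remark}
\newtheorem*{Theor*}{Theorem}
\newtheorem*{Rem*}{Remark}
\newtheorem*{Conv*}{Conventions}
\newtheorem*{Plan}{Plan of the proof}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CF}{CF}
\newcommand{\lind}{\ind^{\log}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
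\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title{{\bfseries Degenerate Lefschetz formula and\\ Borel fixed point theorem for discrete groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that every solvable group of automorphisms of a complex projective variety with nonzero Euler characteristic has a finite orbit. The group is not assumed to be algebraic or to preserve a polarization. Consequently, any group of automorphisms of a smooth such variety has a finite orbit or contains a non-abelian free group. The main tool is a Lefschetz formula for arbitrarily degenerate fixed loci whose local term is a constructible function depending only on the formal germ of the automorphism. This formula can be iterated, and its local term makes sense for complex powers of automorphisms.
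\end{abstract}
\tableofcontents

\section*{Introduction}
There are two classical ways to find a fixed point on a complex projective variety $X$. The first one applies to a single automorphism $f$. By the Lefschetz theorem $f$ has a fixed point as soon as
$$
L(f):=\sum_i(-1)^i\tr\big(f^*_{|H^i(X,\QQ)}\big)\ne 0,
$$
and it follows that if $\chi(X)\neq0$ then every automorphism has a periodic point. The second one applies to a group. By the theorem of Borel \cite{Bor} a connected solvable linear algebraic group acting on $X$ has a fixed point. Hence a solvable group which preserves an ample line bundle has a finite orbit, as one sees by passing to its Zariski closure. Many interesting groups, for instance all infinite groups of automorphisms of K3 surfaces, preserve no ample class and have no Zariski closure to pass to.

In this work we prove a common extension of these two statements about finite orbits.

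\begin{Theor*}[see \ref{thm:borel}]
A solvable group of automorphisms of a complex projective variety $X$ has a finite orbit if and only if it preserves a constructible function with nonzero Euler integral. In particular, it has a finite orbit whenever $\chi(X)\neq0$.
\end{Theor*}

To see where the difficulty lies, recall the categorical approach to the Atiyah-Bott formula \cite{AB} given by Kondyrev and Prikhodko \cite{KP}. For smooth $X$ the trace of $f_*$ on the category of quasi-coherent sheaves is the complex $\Gamma(X^f,\OO_{X^f})$ of functions on the derived fixed locus, and its Euler characteristic is $L(f)$. Since this trace is a complex and not a number, an automorphism $g$ commuting with $f$ acts on it, and one can take a trace again, as in \cite{BN}. If $L(f)\neq0$, then some power of $g$ has nonzero trace, and the coherent Lefschetz formula produces a common periodic point of $f$ and $g$. But now we are left with a number, on which a third automorphism has nothing to act. Transversality, which is assumed in \cite{KP}, cannot be arranged here, because commuting maps cannot be perturbed. So we need a fixed point formula which allows any degeneracy and whose output is an object of the same kind as its input.

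\begin{Theor*}[see \ref{prop:locality} and \ref{thm:lefschetz}]
To an automorphism $f$ of a complex projective variety $X$ and an $f$-invariant constructible function $\phi$ one can attach a constructible function $\Lambda_f\phi$ on $X^f$ such that
$$
L(f,\phi)=\int_{X^f}\Lambda_f\phi\;d\chi ,
$$
and the value of $\Lambda_f\phi$ at $x$ depends only on the formal germ of $(X,f,\phi)$ at $x$. Here $L(f,\phi)$ is the Lefschetz number of $f$ weighted by $\phi$.
\end{Theor*}

Iterating this formula proves the first theorem for finitely generated abelian groups. A solvable group requires one more idea, because the function $\Lambda_{f_r}\cdots\Lambda_{f_1}1$ attached to a normal abelian subgroup depends on the basis $f_1,\dots,f_r$, and conjugation moves the basis. We show that this dependence is algebraic and apply the theorem of Borel to a compactified space of bases. The complex structure is essential at this step: the first theorem is false for real algebraic varieties (example \ref{ex:real}).

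\paragraph*{Plan of the paper.} In the first section we collect what we need about constructible functions and local terms, and express the logarithmic index of a fixed component as the Euler number of a vector field.

In the second section we attach to $f$ a finite tower of blow-ups. The tower does not make the fixed locus non-degenerate. Nevertheless the main calculation (theorem \ref{thm:reduction}) writes the index of $f$ as an explicit integer combination of the indices of $f$ on the strata of the exceptional divisor. Induction on the dimension then gives the operation $\Lambda_f$.

In the last section we prove the fixed point theorem for solvable groups.

\begin{Rem*}
For actions on real surfaces with $\chi\neq0$, fixed points or finite orbits were found by Lima \cite{Lim} and Plante \cite{Pla} for abelian and nilpotent Lie groups, by Hirsch and Weinstein \cite{HW} for analytic actions of supersoluble Lie groups, and by Ghys \cite{Ghy} and Rib\'on \cite{Rib} for discrete nilpotent groups. Bonatti \cite{Bon} treated two commuting analytic vector fields in dimension at most four. For periodic points of groups of algebraic automorphisms see \cite{CD}, \cite{BT}. We are not aware of a published existence theorem for finite orbits of discrete solvable groups in arbitrary dimension.

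Degenerate fixed curves on surfaces were studied by S.~Saito \cite{Sai}, and higher-dimensional fixed loci under non-degeneracy assumptions in \cite{IMT}. Our second theorem is modeled on the theorem of Behrend \cite{Beh}, which does not apply here since the obstruction theory of $X^f$ is not symmetric. The proof uses logarithmic Lefschetz numbers as in \cite{KS} and the idea of Morse \cite{Mor} of computing an index by passing repeatedly to the boundary. The first term of the resulting formula resembles the formula of A'Campo \cite{ACa}.
\end{Rem*}

\begin{Conv*}\
\\
1) A variety is a reduced separated scheme of finite type over $\CC$. A scheme is a separated excellent Noetherian $\QQ$-scheme of finite dimension. Besides schemes of finite type over fields, we only need spectra of their completions.
\\
2) For an automorphism $f$ of a scheme $X$ we denote from now on by $X^f$ the classical fixed point subscheme and by $J_X$ its ideal. Near a fixed point $J_X$ is generated by the functions $f^*g-g$.
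\\
3) Euler characteristics are taken with compact supports.
\end{Conv*}

\section{Constructible functions and local terms}

\subsection{Constructible functions}
We write $\CF(X)$ for the group of $\ZZ$-valued constructible functions on a scheme $X$. If $X$ is of finite type over a field, the Euler characteristic of the geometric fiber defines the integral $\int_X\phi\,d\chi$. For a morphism $p$ of finite type, integration along the fibers defines a pushforward $p_*$ on constructible functions. It commutes with any base change, and for varieties it preserves the integral.

Let $f$ be an automorphism of a projective variety $X$. An $f$-invariant $\phi\in\CF(X)$ can be written as $\sum c_a1_{S_a}$ with $S_a$ closed and invariant, and we set $L(f,\phi):=\sum c_aL(f|_{S_a})$. This is well defined because Lefschetz numbers with compact supports are additive.

\begin{Lemma}\label{lem:power}
If $\int_X\phi\,d\chi\neq0$, then $L(f^m,\phi)\neq0$ for some $m\geq1$.
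\begin{proof}
We have $L(f^m,\phi)=\sum_\alpha n_\alpha\alpha^m$ with finitely many distinct $\alpha\in\CC^\times$ and $\sum n_\alpha=\int\phi\,d\chi$. Now use the Vandermonde determinant.
\end{proof}
\end{Lemma}

We will need the specialization of Verdier \cite{Ver} in the following form.

\begin{Lemma}\label{lem:sp}
Let $W$ be a projective variety and $V$ a discrete valuation ring containing $\CC$, with fraction field $K$ and residue field $\kappa$. There is a homomorphism $\CF(W_K)\to\CF(W_\kappa)$ which preserves the integral and commutes with automorphisms of $W$ and of $V$ over $\CC$.
\begin{proof}
For a closed subset $S\subset W_K$ send $1_S$ to the stalkwise Euler characteristic of the nearby cycles of the constant sheaf on $S$. This is constructible by \cite[Th. finitude, 3.2]{SGA4h}, is additive and natural, and has integral $\chi(S)$ by proper base change.
\end{proof}
\end{Lemma}

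Finally, we recall functorial resolution of singularities.

\begin{Theor}[Temkin {\cite{Tem1}, \cite{Tem2}}]\label{thm:temkin}\
\\
1) A reduced scheme $X$ has a projective resolution $\widetilde X\to X$ which is an isomorphism over the regular locus.
\\
2) For a nowhere dense closed subscheme $Z$ of a regular scheme $X$ there is a sequence of blow-ups $Y\to X$ with centers over $Z$ such that $Y$ is regular and the pullback of $Z$ is a divisor. Its support has simple normal crossings and is the union of the transforms of the successive exceptional divisors, each of which is regular.
\\
Both constructions commute with base change along regular morphisms, up to omitting empty blow-ups.
\end{Theor}

We call the second construction the {\bfseries principalization} of $Z$. An automorphism of $(X,Z)$ lifts to $Y$ and preserves each of the regular divisors above. So it preserves every irreducible component which passes through one of its fixed points.

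\subsection{Logarithmic indices}
Let $f$ be an automorphism of a projective variety $X$ and $Z$ a union of connected components of $X^f$. An equivariant constructible sheaf $\mathcal F$ has a Lefschetz-Verdier local term $\loc_Z(\mathcal F)$. Local terms are additive in exact sequences, commute with proper pushforward, and add up to the global trace. If $X$ is smooth and $\mathcal F$ is constant of rank one, the local term is the usual fixed point index $\ind_Z(X)$, the contribution of $Z$ to the intersection number of the graph with the diagonal. See \cite[III, III B]{SGA5} and \cite{Var}. We write $\ind_Z(S)$ for the index along $Z\cap S$ of the restriction of $f$ to a smooth invariant subvariety $S$, and set it to be zero for any $S$ disjoint from $Z$.

For the rest of this subsection $Y$ is a smooth projective variety of pure dimension $n$ with an automorphism $f$, and $D=\bigcup E_i$ is an invariant divisor with simple normal crossings. We assume that $Y^f\subset D$ and that each irreducible component $E_i$ which meets $Y^f$ is invariant. Put $E_I=\bigcap_{i\in I}E_i$, so that $E_\emptyset=Y$.

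\begin{Def}
For a connected component $Z$ of $Y^f$ define the {\bfseries logarithmic index}
$$
\lind_Z(E_I):=\sum_{J\supset I}(-1)^{|J|-|I|}\ind_Z(E_J).
$$
Call a fixed point {\bfseries neutral} if $f$ acts trivially on the normal line of every $E_i$ through it.
\end{Def}

The set of neutral points is open in $Y^f$, because the multiplier on the normal line of $E_i$ is a regular function on the projective scheme $E_i^f$ and so is locally constant. It is also closed, because for a local equation $z_i$ of $E_i$ the function $f^*z_i/z_i$ equals $1$ at all neutral points, whether they lie on $E_i$ or not. So we may speak of neutral components.

Let $T=T_Y(-\log D)$. The bundle $T|_{E_i}$ has a canonical section, locally equal to $z_i\,\partial/\partial z_i$, and we extend it to a $C^\infty$ section $\partial_i$ of $T$. On $E_I$ the quotient of $T$ by the $\partial_i$, $i\in I$, is the logarithmic tangent bundle of $E_I$. Choose Hermitian metrics on the $\OO(E_i)$ and denote the norm of the canonical section by $|z_i|$; we may assume $|z_i|\le 1$.

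\begin{Lemma}\label{lem:field}
In a neighborhood of a connected component $Z$ of $Y^f$ there is a $C^\infty$ section $v$ of $T$ with the following properties.
\\
1) The zero set of $v$ is $Z$ if $Z$ is neutral and is empty otherwise. For every $I$ the image of $v$ in the logarithmic tangent bundle of $E_I$ vanishes only on $Z$, and its Euler number is $\lind_Z(E_I)$.
\\
2) Suppose $Z$ is neutral and $v(y)=\sum t_i\partial_i(y)$ at a point $y$ near $Z$. Put $S=\sum|t_i|\,|z_i(y)|$. Then at $y$
$$
f^*g-g=O(S),\qquad f^*z_i/z_i-1=t_i+O(S).
$$
Here $g$ is a holomorphic function near a point of $Z$, $z_i$ is an equation of a component through that point, and the constants do not depend on $y$ and the $t_i$.

\begin{proof}
Cover $Z$ by finitely many charts $\alpha$ in which $D=\{z_1\cdots z_l=0\}$, and put $v_\alpha=\sum(f^*z_i-z_i)\,\partial/\partial z_i$. This field is logarithmic. Its components in the standard frame of $T$ are
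$$
b_i=f^*z_i/z_i-1\quad(i\le l),\qquad b_i=f^*z_i-z_i\quad (i>l).
$$
Glue the $v_\alpha$ by a partition of unity to get $v$. As ordinary vector fields $v$ and $v_\alpha$ differ by $o(|v_\alpha|)$. So $v$, as an ordinary field, vanishes exactly on $Z$, and its index on $E_J$ is $\ind_Z(E_J)$. At a fixed point we have $v=\sum b_i\partial_i$ in $T$, the sum being over the components through the point. This gives the zero set of $v$ in $T$.

Now perturb $v$ generically near $Z$ as a section of $T$. Its image in the logarithmic tangent bundle of $E_J$ then has finitely many simple zeros. They lie on no smaller stratum, and the coefficients of $\partial_i$, $i\in J$, are nonzero at them. Each is therefore a simple zero, with the same sign, of the ordinary vector field on every $E_I$ with $I\subset J$. So $\ind_Z(E_I)$ is the sum of the logarithmic Euler numbers of all $E_J$ with $J\supset I$, and 1) follows by M\"obius inversion.

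For 2), work near a point of $Z$ and take for $z_1,\dots,z_l$ the equations of the components through it. By the lemma of Hadamard
\begin{equation}\label{eq:hadamard}
f^*g-g=\sum_{i\le l}c_iz_ib_i+\sum_{i>l}c_ib_i,
\end{equation}
where the $c_i$ are holomorphic and equal $\partial g/\partial z_i$ on $Z$. Replacing $z_i$ by $uz_i$ with $u$ a unit replaces $b_i$ by $b_i+(1+b_i)(f^*u-u)/u$. Apply these two formulas to the coordinates of another chart $\beta$. We get $v_\beta=B_\beta v_\alpha$, where $B_\beta$ is an endomorphism of $T$ which is the identity on $Z$ and fixes $\partial_i$ along $E_i$. Hence $v=Bv_\alpha$ for a $C^\infty$ endomorphism $B$ with the same two properties. It is invertible near $Z$, and $B^{-1}\partial_i=z_i\,\partial/\partial z_i+O(|z_i|)$ in $T$. So $b_i=t_i+O(S)$ for $i\le l$ and $b_i=O(S)$ for $i>l$. It remains to use (\ref{eq:hadamard}) again.
\end{proof}
\end{Lemma}

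\section{Lefschetz formula without transversality}
\begin{Conv*}
We fix an integer $N$ and consider in this section only schemes of dimension at most $N$.
\end{Conv*}

\subsection{The tower of an automorphism}\label{sec:tower}
Let $f$ be an automorphism of a regular scheme $X$ such that $X^f$ is nowhere dense. We construct equivariant modifications
$$
Y=Y_N\longrightarrow\dots\longrightarrow Y_1\longrightarrow Y_0\longrightarrow X,
$$
all of them isomorphisms over $X\setminus X^f$, and invariant effective divisors $R_k$ on $Y_{k-1}$ and $A_k$ on $Y_k$. Pullbacks of divisors are denoted by the same letters.

Let $Y_0$ be the principalization of $X^f$ and $R_1$ the pullback of $X^f$. Suppose $Y_{k-1}$ and $R_k$ are given, and let $J_k$ be the ideal of $Y_{k-1}^f$. Near a fixed point choose an equation $\rho_k$ of $R_k$ and put
$$
a_k:=f^*\rho_k/\rho_k-1,\qquad K_k:=J_k+(a_k).
$$
Another choice of $\rho_k$ changes $a_k$ by an element of $J_k$, so $K_k$ is a well defined ideal sheaf. In the language of \cite{KP}, the function $1+a_k$ on the fixed locus is the Chern character of the equivariant line bundle $\OO(-R_k)$. Let $Y_k$ be the principalization of the product ideal $\OO(-R_1)J_kK_k$. Both $J_k$ and $K_k$ become invertible on $Y_k$, and we define
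$$
K_k\OO_{Y_k}=\OO(-A_k),\qquad J_k\OO_{Y_k}=\OO(-A_k-R_{k+1}).
$$
Informally, $R_{k+1}$ is the locus where $f$ changes $\log\rho_k$ much faster than it changes any regular function on $Y_{k-1}$.

Let $D=\bigcup E_i\subset Y$ be the support of $R_1$. It has simple normal crossings and contains $Y^f$ and all the divisors above.

\begin{Lemma}\label{lem:tower}
The support of $R_{k+1}$ is contained in that of $R_k$. Near a fixed point $y$ of $Y$ we have $a_k\rho_{k+1}\in J_Y$. If $y\in R_{k+1}$, then $a_k$ is an equation of $A_k$, and another choice of $\rho_k$ on $Y_{k-1}$ multiplies it by a unit equal to $1$ on $R_{k+1}$.
\begin{proof}
Where $\rho_k$ is a unit we have $K_k=J_k$, which proves the first claim. Next, $\rho_{k+1}K_k\OO_Y=J_k\OO_Y\subset J_Y$. The last claim follows from $K_k\OO_Y=(a_k)+\rho_{k+1}K_k\OO_Y$ and the lemma of Nakayama.
\end{proof}
\end{Lemma}

\begin{Def}
The {\bfseries level} $\ell(i)$ of $E_i$ is the largest $k\le N+1$ such that $E_i\subset R_k$. If a nonempty set $I$ of components can be ordered as $(i_1,\dots,i_k)$ so that $\ell(i_j)=j$ for $j<k$ and $\ell(i_k)>k$, put
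$$
m_I:=\det\big(\ord_{E_{i_p}}A_q\big)_{1\le p,q\le k}.
$$
For all other $I$ put $m_I=0$.
\end{Def}

\subsection{Calculating the index}

\begin{Theor}\label{thm:reduction}
Suppose that $X$ is a smooth projective variety of pure dimension $n$, and let $Z$ be a connected component of $Y^f$. If $Z$ is not neutral, then $\lind_Z(Y)=0$. If $Z$ is neutral, then
$$
\lind_Z(Y)=\sum_{I\neq\emptyset}m_I\,\lind_Z(E_I).
$$
\end{Theor}

\begin{proof}
The first claim is contained in lemma \ref{lem:field}. So let $Z$ be neutral, and let $U$ be a small neighborhood of $Z$ whose closure contains no other fixed points. Below $C$ denotes various constants which depend only on the data fixed so far, and $\pm$ denotes a sign which depends only on $k$.

\medskip\noindent{\bfseries Step 1: the tubes.} By lemma \ref{lem:field} and the linear independence of the $\partial_i$ near $D$, there are $\delta,C_0>0$ such that
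\begin{equation}\label{eq:compact}
\text{if }\ v(y)=\sum_{|z_i(y)|\le\delta}t_i\partial_i(y),\ \text{ then $|t_i|\le C_0$ and $y$ lies in a fixed compact subset of $U$.}
\end{equation}
This will guarantee that all the zero sets below, including those of homotopies, stay away from the boundary of $U$. Fix $\lambda>2C_0$.

Put $r_k=\prod_i|z_i|^{\ord_{E_i}R_k}$. Let positive numbers $\epsilon_1,\dots,\epsilon_{n+1}$ tend to zero in such a way that $\epsilon_j/\epsilon_{j+1}^q\to0$ for every $q$. All assertions below are made for small enough $\epsilon$. Put $\delta_j=2\epsilon_j^{1/M}$, with $M$ so large that $r_j\le\epsilon_j$ forces $|z_i|\le\delta_j/2$ for some $i$ of level at least $j$. Note that $\delta_j/\epsilon_{j+1}\to0$. Choose a smooth function $\psi$ with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and define
$$
\xi_j=\sum_{\ell(i)\ge j}\psi(|z_i|/\delta_j)\,\partial_i,\qquad
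\Sigma_k=\{y\in U: r_1=\epsilon_1,\dots,r_k=\epsilon_k\},\qquad M_k=\Sigma_k\cap\{r_{k+1}\le\epsilon_{k+1}\}.
$$
On $\Sigma_k$ and for $j<k$, a component of level greater than $j$ has $|z_i|\ge\epsilon_{j+1}>\delta_j$. So there $\xi_j$ involves only components of level exactly $j$. Each of $\xi_1,\dots,\xi_k$ has a coefficient equal to $1$, so they are linearly independent on $\Sigma_k$. The matrix of the derivatives of $\log r_1,\dots,\log r_k$ along the corresponding real fields is, up to $o(1)$, triangular with positive diagonal bounded away from zero. Hence $M_k$ is a manifold with boundary $\Sigma_{k+1}$, and we orient these manifolds as iterated boundaries. Note that $\Sigma_{n+1}=\emptyset$.

Let $T_k=T/\langle\xi_1,\dots,\xi_k\rangle$, a complex vector bundle on $\Sigma_k$, and let $v_k$ be the image of $v$ in it.

\medskip\noindent{\bfseries Step 2: the zeros of $v_k$.} Let $k\ge1$ and suppose that $v=\sum_{j\le k}\tau_j\xi_j$ at a point of $\Sigma_k$. We claim that at this point
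\begin{equation}\label{eq:claim}
\tau_k\neq0,\qquad\operatorname{Re}(a_k/\tau_k)>0,\qquad r_{k+1}<\epsilon_{k+1}.
\end{equation}
Put $S=\sum_j\delta_j|\tau_j|$. By lemma \ref{lem:field} the local generators of $J_Y$ are $O(S)$. So lemma \ref{lem:tower} gives
\begin{equation}\label{eq:upper}
r_{j+1}|a_j|\le CS\qquad(j\le k).
\end{equation}
The function $\rho_j$ is a unit times a monomial. Hence modulo $J_Y$ we have
$$
a_j\equiv\sum_i(\ord_{E_i}R_j)\,h_{ji}\,(f^*z_i/z_i-1),
$$
where $h_{ji}=1$ on $Z$, so that we may assume $|h_{ji}-1|<1/2$. Only components of level at least $j$ occur in this sum. Using lemma \ref{lem:field} again we obtain
\begin{equation}\label{eq:triangular}
a_j=\sum_{l=j}^kc_{jl}\tau_l+O(S),\qquad|c_{jl}|\le C,\quad\operatorname{Re}c_{jj}\ge1/2 .
\end{equation}
For $j<k$ we have $r_{j+1}=\epsilon_{j+1}$. So (\ref{eq:upper}), (\ref{eq:triangular}) and descending induction on $j$ give $|\tau_j|\le C(S/\epsilon_{j+1}+|\tau_k|)$. Therefore
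$$
S\le\delta_k|\tau_k|+C\sum_{j<k}\delta_j\big(S/\epsilon_{j+1}+|\tau_k|\big).
$$
Since $\delta_j/\epsilon_{j+1}$ and $\delta_j/\delta_k$ tend to zero, it follows that $S\le2\delta_k|\tau_k|$. If $\tau_k=0$, then $S=0$ and $v=0$, which is impossible outside $D$. Now (\ref{eq:triangular}) reads $a_k=\tau_k(c_{kk}+O(\delta_k))$, and then (\ref{eq:upper}) gives $r_{k+1}\le C\delta_k<\epsilon_{k+1}$. This proves (\ref{eq:claim}).

\medskip\noindent{\bfseries Step 3: passing to the boundary.} Glue the local functions $a_j$ by a partition of unity to a $C^\infty$ function on $U$, again denoted $a_j$. It still satisfies (\ref{eq:claim}). By lemma \ref{lem:tower}, near $R_{j+1}$ it is locally an equation of $A_j$ times a nowhere vanishing $C^\infty$ function. So $\theta_j=da_j/(2\pi\sqrt{-1}\,a_j)$ is a closed form on $M_k$ for $j\le k$.

For a section $s$ of $T_k$ whose zero set is compact and misses $\partial M_k$, let $e(s)$ be an Euler form supported near this zero set. Put
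$$
P_k=\int_{M_k}\theta_1\wedge\dots\wedge\theta_k\wedge e(v_k),\qquad
Q_k=\int_{M_k}\theta_1\wedge\dots\wedge\theta_k\wedge e(v_k+\lambda\xi_{k+1}).
$$
The first number is defined by (\ref{eq:claim}) and the second by (\ref{eq:compact}). We have $P_0=\lind_Z(Y)$, $Q_0=0$ and $P_{n+1}=0$.

Apply the Stokes formula to the section $v_k+t\xi_{k+1}$ on $M_k\times[0,\lambda]$. On $\Sigma_{k+1}$ choose a splitting $T_k=\CC\xi_{k+1}\oplus T_{k+1}$, in which this section is $(\tau+t,v_{k+1})$. Near the zeros of $v_{k+1}$ we have $0<|\tau|<\lambda$. Integrating the Euler form of $\tau+t$ over $t$ gives there a closed $1$-form dual to the locus $\tau\in\mathbb R_{<0}$. Up to sign it is cohomologous to $d\tau/(2\pi\sqrt{-1}\,\tau)$, and hence to $\theta_{k+1}$ by (\ref{eq:claim}). Also by (\ref{eq:claim}), all the zeros of $v_{k+1}$ lie in $M_{k+1}$. Thus $P_k=Q_k\pm P_{k+1}$, and
\begin{equation}\label{eq:sum}
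\lind_Z(Y)=\sum_{k=1}^n\pm Q_k .
\end{equation}

\medskip\noindent{\bfseries Step 4: the numbers $Q_k$.} Fix $k\geq1$ and divide the components of $D$ into $k$ groups: those of level $1$, \dots, those of level $k-1$, and those of level at least $k$. For $j\le k$ let $\eta_j$ be the sum of $\psi(|z_i|/\delta)\partial_i$ over the $j$-th group. Let $\eta_{k+1}$ be the same sum over the components of level greater than $k$. These fields do not depend on $\epsilon$.

On $M_k$ deform each $\xi_j$ linearly to $\eta_j$. The first $k$ fields remain independent, and no zero appears on $\partial M_k$. Indeed, suppose that $v+\lambda\xi_{k+1}=\sum\tau_j\xi_j$ at a point of $\partial M_k$ for the deformed fields. Some component of level $k$ has coefficient $1$ in $\xi_k$ and $0$ in $\xi_{k+1}$, so $|\tau_k|\le C_0$ by (\ref{eq:compact}). Some component of level greater than $k$ has coefficient $1$ in $\xi_{k+1}$, so $\lambda\le C_0+|\tau_k|$. This contradicts the choice of $\lambda$.

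So we may compute $Q_k$ using the section $s=v+\lambda\eta_{k+1}$ of $T/\langle\eta_1,\dots,\eta_k\rangle$. This bundle is defined on the fixed open set $\Omega\subset U$ where each group has a member with $|z_i|<\delta/2$. Write $\Omega=\Omega^0\cup\Omega^+$, according to whether such a member of the last group can be taken of level $k$ or of level greater than $k$. By the argument just given $s$ has no zeros in $\Omega^0\cap\Omega^+$. Let $e^+$ be the part of the Euler form of $s$ supported near its zeros in $\Omega^+$. We have $M_k\subset\Omega^+$, while the points of $\Sigma_k\setminus M_k$ tend to the components of level $k$. Hence
$$
Q_k=\int_{\Sigma_k}\theta_1\wedge\dots\wedge\theta_k\wedge e^+ ,
$$
and now the integrand does not depend on $\epsilon$.

Locally $\theta_q$ is $\sum_i(\ord_{E_i}A_q)\,dz_i/(2\pi\sqrt{-1}\,z_i)$ plus a smooth form. Recall the residue formula for tubes with normal crossings \cite{CH}. Let $|I|\le k$ and let $\omega$ be a smooth form with compact support in a chart. Then the integral of $\bigwedge_{i\in I}dz_i/(2\pi\sqrt{-1}\,z_i)\wedge\omega$ over $\Sigma_k$ tends to $\pm\int_{E_I}\omega$ if $I$ consists of one member of each group, taken in order, and tends to zero otherwise. The first case is exactly the one where $\Sigma_k$ is a $k$-torus bundle over the generic part of $E_I$. The form $e^+$ vanishes on $E_I$ if the last member of $I$ has level $k$. So
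$$
\lim Q_k=\pm\sum_{|I|=k}m_I\int_{E_I}e(s).
$$
On $E_I$ with $I=(i_1,\dots,i_k)$ deform $\eta_j$ linearly to $\partial_{i_j}$ for $j\le k$, and then $\lambda$ to $0$. By (\ref{eq:compact}) the zero set stays compact, so the last integral is $\lind_Z(E_I)$ by lemma \ref{lem:field}.

Substituting into (\ref{eq:sum}) gives the theorem up to a sign for each $k$. To find the sign, run the same Stokes and residue calculation for the section $(z_1,\dots,z_k)$ of the trivial bundle on $\CC^k$, with $r_j=|z_j|$, $a_j=z_j$ and $\xi_j$ the basis vectors. Only the $k$-th term survives and the Euler number is $1$. So all the signs are positive.
\end{proof}

\begin{Ex}
The proof uses only the properties of the tower listed in lemma \ref{lem:tower}, so in examples we may choose the blow-ups by hand. Let $f(x,y)=(x,y)/(1+y)$, a transvection of $\mathbb P^2$. Its fixed scheme is the line $E_1=\{y=0\}$ with an embedded point at the origin. Take for $Y$ the blow-up of the origin, with exceptional curve $E_2$. In the coordinates $x=u$, $y=uw$ we have $f(u,w)=(u/(1+uw),w)$. So $R_1=E_1+2E_2$, $A_k=E_1+E_2$, and $R_k=E_2$ for $k\ge2$. The only nonzero coefficient is $m_{\{2\}}=1$, and the logarithmic index is $\chi(E_2\setminus E_1)=1$. Adding $\chi(X^f)=2$ we get $3=L(f)$.
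\end{Ex}

\subsection{The local index function}

\begin{Def}\label{def:lambda}
Let $f$ be an automorphism of a reduced scheme $X$. We define a function $\lambda_f(X)\in\CF(X)$ supported on $X^f$ by induction on the dimension.
\\
1) Let $X$ be regular. On the connected components contained in $X^f$ put $\lambda_f(X)=1$. On the union of the other components form the tower of subsection \ref{sec:tower}, and let $p\colon Y^\flat=\coprod_{J\neq\emptyset}E_J\to X$ be the natural map. Let $w$ be the function on $Y^\flat$ which equals $\sum_{I\subset J}(-1)^{|J|-|I|}m_I$ at the points of $E_J$ that are neutral fixed points of $Y$, and zero elsewhere. Put
$$
\lambda_f(X):=1_{X^f}+p_*\big(w\cdot\lambda_f(Y^\flat)\big).
$$
2) In general let $\pi\colon\widetilde X\to X$ be the functorial resolution and $S$ the singular locus. Giving $S$ and $\pi^{-1}S$ their reduced structures, put
$$
\lambda_f(X):=\pi_*\lambda_f(\widetilde X)-\pi_*\lambda_f(\pi^{-1}S)+\lambda_f(S).
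$$
Finally, for an invariant constructible subset $S$ of a scheme $X$ put recursively $\Lambda_f1_S:=\lambda_f(\overline S)-\Lambda_f1_{\overline S\setminus S}$, and for an invariant $\phi\in\CF(X)$ put $\Lambda_f\phi:=\sum_c c\,\Lambda_f1_{\{\phi=c\}}$.
\end{Def}

\begin{Prop}\label{prop:locality}
Let $q\colon X'\to X$ be an equivariant regular morphism of schemes with automorphisms, such that $(X')^f=X^f\times_XX'$. Then $\Lambda_f(q^*\phi)=q^*\Lambda_f\phi$. In particular:
\\
1) $\Lambda_f\phi$ is invariant under every automorphism of $X$ which commutes with $f$ and preserves $\phi$.
\\
2) For a variety $X$, the operation $\Lambda_f$ commutes with extension of the ground field, and the value of $\Lambda_f\phi$ at a fixed point $x$ can be computed on $\Spec\widehat\OO_{X,x}$.
\begin{proof}
For any equivariant $Y\to X$ we have $(Y\times_XX')^f=Y^f\times_{X^f}(X')^f=Y^f\times_XX'$, so the hypothesis persists under base change. By theorem \ref{thm:temkin} and induction on $k$, the ideals $J_k,K_k$, the schemes $Y_k$ and the divisors $A_k,R_k$ commute with base change along $q$. A component of $D$ pulls back to a disjoint union of components with the same multiplicities. So $Y^\flat$ and $w$ commute with base change as well. The same holds for singular loci, reduced structures, closures of constructible sets and pushforwards of functions. These are all the ingredients of definition \ref{def:lambda}.
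\end{proof}
\end{Prop}

\begin{Theor}[Degenerate Lefschetz formula]\label{thm:lefschetz}
Let $f$ be an automorphism of a projective variety $X$. For every invariant $\phi\in\CF(X)$ we have
$$
L(f,\phi)=\int_{X^f}\Lambda_f\phi\;d\chi .
$$
If $X$ is smooth, then $\ind_Z(X)=\int_Z\lambda_f(X)\,d\chi$ for every connected component $Z$ of $X^f$.
\begin{proof}
We prove the second claim by induction on the dimension. We may assume that $X$ is connected and $f$ is not the identity. Let $j$ and $j'$ be the embeddings of $X\setminus X^f$ into $X$ and into $Y$. Use additivity and proper pushforward of local terms, together with the resolution of $j'_!\QQ$ by the constant sheaves on the $E_J$. We get
$$
\ind_Z(X)=\chi(Z)+\loc_Z(j_!\QQ)=\chi(Z)+\sum_{Z'}\lind_{Z'}(Y),
$$
where $Z'$ runs over the connected components of $Y^f$ above $Z$. By theorem \ref{thm:reduction}, the last sum is the sum of the indices of the fixed components of $Y^\flat$ above $Z$, weighted by $w$. The function $w$ is locally constant on $(Y^\flat)^f$. So by induction this sum equals $\int_Zp_*(w\cdot\lambda_f(Y^\flat))\,d\chi$, as claimed.

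Summing over $Z$ proves the first claim for smooth $X$ and $\phi=1$. The general case follows, since Lefschetz numbers satisfy the remaining recursions of definition \ref{def:lambda}.
\end{proof}
\end{Theor}

\section{Borel fixed point theorem for discrete groups}

\subsection{Statement of the fixed point theorem}

\begin{Theor}\label{thm:borel}
Let $\Gamma$ be a virtually solvable group acting by automorphisms on a projective variety $X$. Then $\Gamma$ has a finite orbit if and only if there is a $\Gamma$-invariant $\phi\in\CF(X)$ with $\int_X\phi\,d\chi\neq0$. In particular, $\Gamma$ has a finite orbit if $\chi(X)\neq0$.
\end{Theor}

The last condition holds for every nonempty $X$ without odd rational cohomology, for example for K3 surfaces and their Hilbert schemes of points.

\begin{Cor}
Any family of commuting automorphisms of a projective variety with $\chi(X)\neq0$ has a common periodic point.\qed
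\end{Cor}

\begin{Cor}
Let $X$ be a smooth connected projective variety with $\chi(X)\neq0$. Then every subgroup of $\Aut(X)$ has a finite orbit or contains a non-abelian free group. In particular, every amenable subgroup has a finite orbit.
\begin{proof}
By the Tits alternative of \cite{CWZ}, a subgroup of $\Aut(X)$ without non-abelian free subgroups is virtually solvable.
\end{proof}
\end{Cor}

\begin{Ex}
A non-torsion translation of an elliptic curve shows that some assumption on $X$ is needed, and the action of $\operatorname{PGL}_2(\ZZ)$ on $\mathbb P^1$ shows that some assumption on $\Gamma$ is needed. The Klein four-group acting on $\mathbb P^1$ shows that one cannot ask for a fixed point.
\end{Ex}

\begin{Ex}\label{ex:real}
The theorem is false over $\mathbb R$; the following is a discrete form of an example in \cite{HW}. Let $\mathfrak o\subset\CC$ be the ring of integers of a non-real cubic field and $u\in\mathfrak o$ a unit of infinite order. The maps $z\mapsto u^mz+a$ with $a\in\mathfrak o$ form a solvable group $\ZZ^3\rtimes\ZZ$. It acts on $\CC=\mathbb R^2$ and hence on $\mathbb{RP}^2$, which has Euler characteristic $1$. The orbits in $\mathbb R^2$ are infinite. No nonzero power of $u$ is real, so $u$ acts on the line at infinity by an irrational rotation. Thus there is no finite orbit. On $\mathbb{CP}^2$ the same group fixes the two circular points.
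\end{Ex}

\begin{Rem}
We do not know whether $\chi(X)\neq0$ can be replaced by $\chi(X,\OO_X)\neq0$, which is enough for a single automorphism. The method says nothing about positive characteristic or about non-invertible maps.
\end{Rem}

\subsection{Proof of the fixed point theorem}

\begin{Plan}
Call an object {\bfseries virtually invariant} if it is invariant under a subgroup of finite index in $\Gamma$. We show that the Euler characteristic of $X$ can be pushed onto a smaller subvariety in the following sense.
\end{Plan}

\begin{Prop}\label{prop:descent}
Let $X$ be a smooth connected projective variety with $\chi(X)\neq0$ and let $\Gamma\subset\Aut(X)$ be an infinite solvable group. Then there is a virtually invariant constructible function which has nonzero integral and is supported on a proper closed subset of $X$.
\end{Prop}

\begin{proof}[Proof of theorem \ref{thm:borel}]
The indicator function of a finite orbit has nonzero integral. Conversely, let $\phi$ be given; we may assume $\Gamma$ is solvable. The function $\phi$ is a linear combination of indicator functions of virtually invariant irreducible closed subvarieties. So there is such a subvariety $S$ with $\chi(S)\neq0$, and we choose it of minimal dimension. Then every virtually invariant function supported in smaller dimension has integral zero.

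Replace $\Gamma$ by the stabilizer of $S$, and let $\pi\colon\widetilde S\to S$ be the functorial resolution. The function $\pi_*1-1_S$ is invariant and supported in smaller dimension, so $\chi(\widetilde S)=\chi(S)\neq0$. If the image of $\Gamma$ in $\Aut(\widetilde S)$ were infinite, the pushforward of the function given by proposition \ref{prop:descent} would contradict minimality. So the image is finite, and every point of $S$ has a finite orbit.
\end{proof}

We first dispose of the case which is governed by algebraic groups.

\begin{Lemma}\label{lem:algebraic}
Proposition \ref{prop:descent} holds if $\Gamma\cap\Aut^0(X)$ is infinite.
\begin{proof}
Let $G$ be the identity component of the Zariski closure of $\Gamma\cap\Aut^0(X)$, and let $G'$ be its maximal connected affine subgroup. Both are solvable and normalized by $\Gamma$, and $\dim G>0$. If $G'$ is trivial, then $G$ is an abelian variety acting faithfully, hence with finite stabilizers. This gives a vector field without zeros, contrary to $\chi(X)\neq0$. If $G'$ is a nontrivial torus, then $\chi(X^{G'})=\chi(X)$ and we take the indicator function of $X^{G'}$.

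Otherwise the center of the unipotent radical of $G'$ is a nonzero vector group, on which $\Gamma$ acts linearly. By the Lie-Kolchin theorem it contains a virtually invariant line $\mathbb G_a$. The map $x\mapsto\lim_{t\to\infty}t\cdot x$ from $X$ to $X^{\mathbb G_a}$ is a morphism on each stratum of a finite stratification, and it commutes with the normalizer of $\mathbb G_a$. The pushforward of $1$ along this map is the required function.
\end{proof}
\end{Lemma}

From now on assume that $\Gamma\cap\Aut^0(X)$ is finite. The kernel of the action of $\Aut(X)$ on the N\'eron-Severi lattice has finitely many components \cite{Lie}, and solvable subgroups of $\GL_m(\ZZ)$ are polycyclic. So $\Gamma$ is an infinite polycyclic group, and therefore it has a normal free abelian subgroup of finite rank $r\ge1$; see \cite[Chapters 1, 2]{Seg}.

Let $g_1,\dots,g_r$ be a basis of this subgroup, and take $N=\dim X$. By lemma \ref{lem:power}, proposition \ref{prop:locality} and theorem \ref{thm:lefschetz} we can choose one after another positive powers $f_i$ of $g_i$ such that each of the functions $\Lambda_{f_i}\cdots\Lambda_{f_1}1$ is invariant under all the $g_j$ and has nonzero integral. Put
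$$
A:=\langle f_1,\dots,f_r\rangle,\qquad\nu:=\Lambda_{f_r}\cdots\Lambda_{f_1}1 .
$$
There are finitely many subgroups of a given index in $\ZZ^r$. So after passing to a subgroup of finite index in $\Gamma$ we may assume that $\Gamma$ normalizes $A$. Let $I$ be the ideal of the fixed point scheme of $A$ and $W$ the underlying variety. Then $W$ is a proper $\Gamma$-invariant closed subset, $\nu$ is supported on $W$, and $\int\nu\,d\chi\neq0$.

The function $\nu$ need not be virtually invariant. To control its translates we interpolate the conjugates of the $f_i$ on the formal completion $\widehat X$ of $X$ along $W$. For $\gamma\in\Gamma$ let $m(\gamma)\in\GL(A)$ be the map $a\mapsto\gamma^{-1}a\gamma$.

\begin{Lemma}\label{lem:interpolation}
After passing to a subgroup of finite index in $\Gamma$, the following holds. For every field $K\supset\CC$ and every $h\in\GL(A\otimes K)$ there are commuting automorphisms $f_1^h,\dots,f_r^h$ of $\widehat X_K$, equal to the identity modulo $I$. Modulo each power of $I$ they are polynomial in $h$, and for $\gamma\in\Gamma$
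$$
f_i^{m(\gamma)}=\gamma^{-1}f_i\gamma,\qquad f_i^{m(\gamma)h}=\gamma^{-1}f_i^h\gamma .
$$
\begin{proof}
The group $A$ acts $\OO_X/I$-linearly on the coherent sheaf $I/I^2$, whose endomorphism algebra is finite-dimensional. So $I/I^2$ is a sum of generalized eigensheaves for finitely many characters of $A$. The group $\Gamma$ permutes these characters, and we may assume that it fixes each of them.

Each $I^j/I^{j+1}$ is a quotient of a symmetric power of $I/I^2$. Hence $\CC[A]$ acts on $\OO_X/I^k$ through a finite-dimensional quotient, supported at products of the characters above. The generalized eigenspaces form a grading of the sheaf of rings $\OO_X/I^k$, and $\Gamma$ preserves each graded piece. So $a\in A$ acts as $s(a)\exp(u(a))$. Here $s(a)$ is a ring automorphism which is scalar on each piece, and $u(a)$ is a nilpotent derivation, additive in $a$. These operators commute with each other and are compatible as $k$ varies. Conjugation by $\gamma$ fixes $s(a)$ and takes $u(a)$ to $u(m(\gamma)a)$. It remains to extend $u$ linearly to $A\otimes K$ and to let $f_i^h$ act as $s(f_i)\exp(u(hf_i))$.
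\end{proof}
\end{Lemma}

Let $H\subset\GL(A\otimes\CC)$ be the Zariski closure of $m(\Gamma)$. It is solvable, and we may assume it is connected. Put $K=\CC(H)$ and let $h\in H(K)$ be the generic point. The group $\Gamma$ acts on $W\times H$ by $(x,y)\mapsto(\gamma x,m(\gamma)^{-1}y)$, and hence on $W_K$.

\begin{Lemma}\label{lem:generic}
There is a $\Gamma$-invariant function $\Phi\in\CF(W_K)$ with $\int\Phi\,d\chi=\int\nu\,d\chi$.
\begin{proof}
For an affine open $\Spec R\subset X$, the $I$-adic completion $\widehat R_K$ of $R\otimes K$ is a regular ring of dimension at most $N$, and it is excellent \cite{Val}. The $f_i^h$ act on its spectrum. So we can form the function $\Lambda_{f_r^h}\cdots\Lambda_{f_1^h}1$ and restrict it to $W_K$. By proposition \ref{prop:locality} its value at a point of $W_K$ can be computed on the completed local ring at that point. Hence these functions glue to some $\Phi\in\CF(W_K)$. It is $\Gamma$-invariant by the second identity of lemma \ref{lem:interpolation}.

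Extend $\Phi$ in any way to a constructible function on $W\times H$. The integral of $\Phi(-,y)$ equals $\int_{W_K}\Phi\,d\chi$ for all $y$ in a dense open subset of $H$. So it is enough to find $\gamma\in\Gamma$ with $m(\gamma)$ in this subset such that
\begin{equation}\label{eq:fiber}
\Phi(x,m(\gamma))=\nu(\gamma x)\qquad\text{for all }x\in W(\CC).
\end{equation}
Since $m(\Gamma)$ is dense in the irreducible variety $H$, there is an ultrafilter on $\Gamma$ which contains the preimage of every dense open subset of $H$. We show that it contains the set of $\gamma$ satisfying (\ref{eq:fiber}).

Let $\mathbf C$ be the corresponding ultrapower of $\CC$. The family $(m(\gamma))_\gamma$ is a point of $H(\mathbf C)$ lying over the generic point, and so it defines an embedding $K\subset\mathbf C$. Take any family of points $x_\gamma\in W(\CC)$, and let $x=(x_\gamma)$ and $x'=(\gamma x_\gamma)$ be the resulting points of $W(\mathbf C)$. The $k$-th infinitesimal neighborhood of $x$ in $X_{\mathbf C}$ is the ultraproduct of those of the points $x_\gamma$, and likewise for $x'$. Hence the maps $\gamma$ induce an isomorphism
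$$
\Spec\widehat\OO_{X_{\mathbf C},x}\;\simeq\;\Spec\widehat\OO_{X_{\mathbf C},x'} .
$$
By the first identity of lemma \ref{lem:interpolation} and polynomiality in $h$, it takes $f_i^h$ to $f_i$.

The left-hand side maps to $\Spec\widehat R_K$ for a suitable $R$, and the right-hand side maps to $X$. Both maps are formally smooth at the closed point and have excellent targets, so they are regular \cite{And}. They also satisfy the condition on fixed schemes in proposition \ref{prop:locality}, since the automorphisms are continuous and $\mathbf C$-linear. Applying that proposition $r$ times on each side we get $\Phi(x)=\nu(x')$. Both functions are constructible, so this means that $\Phi(x_\gamma,m(\gamma))=\nu(\gamma x_\gamma)$ for all $\gamma$ in a member of the ultrafilter. If (\ref{eq:fiber}) failed on a member of the ultrafilter, we could choose each $x_\gamma$ to be a point where it fails, and we would get a contradiction.
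\end{proof}
\end{Lemma}

\begin{proof}[Proof of proposition \ref{prop:descent}]
By lemma \ref{lem:algebraic} we may assume that we are in the situation above. Let $B_0$ be the closure of $H$ in the projective completion of the vector space $\operatorname{End}(A\otimes\CC)$. It is a projective $H$-variety with function field $K$.

Suppose an irreducible projective $H$-variety $B_j$ of positive dimension is given. By the theorem of Borel it has a fixed point. Blow up this point, normalize, and let $B_{j+1}$ be an irreducible component of the exceptional divisor. It is $H$-invariant because $H$ is connected. So it defines an invariant discrete valuation ring in $\CC(B_j)$ with residue field $\CC(B_{j+1})$. After $\dim H$ steps we arrive at a point.

Specialize $\Phi$ along this chain of valuation rings by lemma \ref{lem:sp}. We obtain a $\Gamma$-invariant constructible function on $W$ whose integral is $\int\nu\,d\chi\neq0$.
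\end{proof}

\end{document}
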